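\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\Fo}{\mathfrak{o}}
\newcommand{\Fp}{\mathfrak{p}}
\newcommand{\bs}{\backslash}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[A theorem of Jacquet and Liu]{A short proof of a theorem of Jacquet and Liu}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem on which Jacquet and Liu base their
approach to the converse theorem for $GL_n$. It also closes a gap in the
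original argument.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $F$ is a global field, $\BA$ is its adele ring, $\psi\neq1$ is a
character of $F\bs\BA$, and $n\geq4$. Consider an irreducible generic
representation $\pi$ of $GL_n(\BA)$ with central character trivial on
$F^\times$. Summing the Whittaker function of a vector $\xi$ over each of the
two standard mirabolic subgroups produces two functions $U_\xi$ and $V_\xi$.
They agree for every $\xi$ exactly when $\pi$ is cuspidal automorphic.

From the analytic properties of the twists of $\pi$ by $GL_j$, $j\leq m$,
Cogdell and Piatetski-Shapiro (\cite{CPS99}, \cite{Cog02}) derive an identity
$\CE(n,m)$ between Fourier coefficients of $U_\xi$ and $V_\xi$. The identity
$\CE(n,n-2)$ disposes of every Fourier coefficient of $U_\xi-V_\xi$ along the
highest root group, except the constant term. The main theorem of Jacquet and
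Liu \cite{JL} states that this constant term vanishes if and only if
$\CE(n,n-3)$ holds. Their argument first converts $\CE(n,n-3)$ into the
vanishing of a triple integral. It then combines a theory of additively
separable functions with a long computation on Bruhat cells.

We use neither the conversion nor separable functions, and the computation is
replaced by a remark on permutations. Expanding $U_\xi-V_\xi$ one column at a
time, in the manner of Piatetski-Shapiro and Shalika \cite{Sha74}, we find that
the constant term vanishes if and only if $\CE(n,m)$ holds for all $m\leq n-3$.
This purely global argument already gives the theorem for $n=4$ and, for every
$n$, all the applications made in \cite{JL}.

For the theorem as stated, it remains to see that $\CE(n,n-3)$ implies the
identities below it. We do this with test vectors at one finite place. In
\cite{JL} this difficulty lies in the conversion to the triple integral, whose
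proof has a gap. Remark \ref{Gap} locates the gap, and shows that if the
conversion is granted, the theorem follows in a few lines from Lemma
\ref{Cuspidal} alone.

Section 2 fixes the notation and states the theorem. Section 3 contains the
column expansion, and Section 4 completes the proof. As a by-product, the twists
by $GL_{n-2}$ turn out to be superfluous in the converse theorem when $n\geq5$
(Remark \ref{Fewer}).

\section{Preliminaries and the main result}

Put $G=GL_n$. We write $e_i$ for the standard column vectors and $E_{i,j}$ for
the matrix units. Let $U_n$ be the upper unitriangular group,
$Z=\{I+tE_{1,n}\}$ its center, and $\psi(u)=\psi(\sum_i u_{i,i+1})$ for
$u\in U_n(\BA)$. Let $P_n\subset G$ consist of the matrices with last row
${}^te_n$, and $R_n\subset G$ of those with first column $e_1$. The unipotent
radicals of the standard parabolic subgroups of types $(k,n-k)$ and
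$(m+1,1,\ldots,1)$ are denoted by $N_k$ and $Y_m$. Thus $Y_0=U_n$ and
$Y_{n-1}=\{I\}$.

Our hypotheses on $\pi=\bigotimes'_v\pi_v$ are those of \cite{JL}. The $\pi_v$
are irreducible, admissible and generic, and are taken in their
Casselman--Wallach completions at the infinite places. The Satake parameters and
their inverses are bounded by a fixed power of $q_v$. The central character is
trivial on $F^\times$. For $\xi$ in the space $V_\pi$ of $\pi$, with
$\psi$-Whittaker function $W_\xi$, the series
\[
U_\xi(g)=\sum_{\gamma\in U_n(F)\bs P_n(F)}W_\xi(\gamma g),\qquad
V_\xi(g)=\sum_{\gamma\in U_n(F)\bs R_n(F)}W_\xi(\gamma g)
\]
converge absolutely and uniformly on compact sets (\cite[Section 6]{CPS94}).

It is convenient to work with linear forms $\ell$ on $V_\pi$, on which $G(\BA)$
acts by $(\ell g)(\xi)=\ell(g\xi)$. Set
\[ U(\xi)=U_\xi(I),\qquad V(\xi)=V_\xi(I),\qquad D=U-V. \]
The form $U$ is fixed by $F^\times P_n(F)$ and the form $V$ by
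$F^\times R_n(F)$. So, for a non-zero rational row $\lambda$ and a non-zero
rational column $x$, we may define
\begin{align*}
U[\lambda]&=U\gamma &&\text{for any $\gamma\in G(F)$ with last row $\lambda$},\\
V[x]&=V\gamma &&\text{for any $\gamma\in G(F)$ with $\gamma x\in Fe_1$}.
\end{align*}
Then $U[\lambda]\gamma=U[\lambda\gamma]$ and $V[x]\gamma^{-1}=V[\gamma x]$ for
all $\gamma\in G(F)$.

Let $N$ be a unipotent subgroup such that $N(F)$ fixes $\ell$. Give
$[N]=N(F)\bs N(\BA)$ volume $1$. For a character $\theta$ of $N(\BA)$ trivial on
$N(F)$, put
\[ \ell_{N,\theta}(\xi)=\int_{[N]}\ell(u\xi)\,\overline{\theta}(u)\,du , \]
and write $\ell_N$ for the constant term $\ell_{N,1}$. Two rules will be used
constantly:
\begin{align}
\ell_{N,\theta}\,\gamma&=(\ell\gamma)_{\gamma^{-1}N\gamma,\ \theta(\gamma\,\cdot\,\gamma^{-1})}
 &&\text{for $\gamma\in G(F)$},\label{conj}\\
\ell_{N,\theta}&=(\ell_{N',\theta})_{N,\theta}
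 &&\text{for $N'$ normal in $N$}.\label{stages}
\end{align}

Finally, put
\[ \BP_m\ell=\ell_{Y_m,\psi},\qquad \Delta_m=\BP_m\bigl(U-V[e_{m+1}]\bigr). \]
For $m\leq n-2$, \emph{condition $\CE(n,m)$} is that $\Delta_m=0$. This is the
identity $\BP^n_m(U_\xi)=\BP^n_m(V^m_\xi)$, $\xi\in V_\pi$, of \cite{JL}. Indeed,
there $V^m_\xi(g)=V_\xi(\alpha_mg)$, where $\alpha_m\in P_n(F)$ is a permutation
matrix with $\alpha_me_{m+1}=e_1$, so that $U-V[e_{m+1}]=D\alpha_m$.

\emph{Condition $\CA(n,m)$} asks that, for each cuspidal automorphic
representation $\tau$ of $GL_m(\BA)$, the complete $L$-function
$L(s,\pi\times\tau)$ be entire, bounded in vertical strips, and equal to
$\epsilon(s,\pi\times\tau,\psi)L(1-s,\widetilde\pi\times\widetilde\tau)$. The
following result is needed only for the applications.

\begin{theorem}[Cogdell, Piatetski-Shapiro; \cite{CPS99}, Section 5 of \cite{Cog02}]\label{CPS}
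Let $1\leq m\leq n-2$. The conditions $\CA(n,j)$, $1\leq j\leq m$, together
imply $\CE(n,m)$.
\end{theorem}

Here are the statements that we prove.

\begin{theorem}[Jacquet, Liu; Theorem 2.4 of \cite{JL}]\label{Main}
For $n\geq4$, condition $\CE(n,n-3)$ holds if and only if $D_Z=0$, that is,
\[ \int_{F\bs\BA}(U_\xi-V_\xi)(I+tE_{1,n})\,dt=0\quad\text{for all }\xi\in V_\pi . \]
\end{theorem}

\begin{corollary}\label{Converse}
If $\CA(n,j)$ holds for $1\leq j\leq n-3$, then $D_Z=0$. If $\CA(n,n-2)$ holds
as well, then $U=V$, so that $\pi$ is cuspidal automorphic.
\end{corollary}

\section{Expansion along the columns}

The first lemma is classical (see \cite{JPSS79} and \cite[Section 6]{CPS94}). It
contains Proposition 4.1 of \cite{JL}. We include a proof.

\begin{lemma}\label{Cuspidal}
Let $\ell$ be $U$ or $V$. Then $\ell_{N_k}=0$ for $1\leq k\leq n-1$, and
$\ell_{U_n,\psi}(\xi)=W_\xi(I)$. In particular, $D_{N_k}=0$ and $\BP_0D=0$.
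\end{lemma}

\textsc{Proof:} Let $(N,\theta)$ be $(N_k,1)$ or $(U_n,\psi)$. Group the terms
of the series for $\ell$ into $N(F)$-orbits. The orbit of $\gamma$ contributes
\[ \int_{N_\gamma(F)\bs N(\BA)}W_\xi(\gamma u)\,\overline\theta(u)\,du,
\qquad N_\gamma=N\cap\gamma^{-1}U_n\gamma, \]
to $\ell_{N,\theta}(\xi)$. Integrating first over $[N_\gamma]$, we get $0$ unless
\begin{equation}\label{compatible}
\psi(\gamma u\gamma^{-1})=\theta(u)\quad\text{for all }u\in N_\gamma(\BA).
\end{equation}
By the Bruhat decomposition we may take $\gamma=w^{-1}b$, where $b$ is upper
triangular and $w$ is a permutation fixing $n$ or $1$. The elements
\[ u_t=b^{-1}(I+tE_{w(i),w(i+1)})\,b \]
satisfy $\psi(\gamma u_t\gamma^{-1})=\psi(t)$. So \eqref{compatible} fails if,
for some $i$, they all lie in the kernel of $\theta$.

Let $N=N_k$. The sequence $w(1),\ldots,w(n)$ ends with $n$ or starts with $1$.
Hence $w(i)\leq k<w(i+1)$ for some $i$, and then $u_t\in N_k$. Thus no orbit
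contributes.

Let $N=U_n$ and $w\neq1$. If $w(n)=n$, let $i$ be the last index moved by $w$.
Otherwise $w(1)=1$, and we let $i+1$ be the first index moved. In both cases
$w(i+1)\geq w(i)+2$, so $u_t$ is in the commutator subgroup of $U_n$ and the
orbit does not contribute. If $w=1$ we may take $\gamma$ diagonal. Then
\eqref{compatible} forces $\gamma$ to be scalar, hence equal to $I$, and this
orbit gives $W_\xi(I)$. \qed

\medskip

Let $0\leq m\leq n-2$. The group $Y_m$ is the semidirect product of $Y_{m+1}$
and the abelian column group $\{I+\sum_{i\leq m+1}t_iE_{i,m+2}\}$. The Fourier
coefficients of $\BP_{m+1}D$ along this column group are therefore the forms
$D_{Y_m,\theta_a}$, where $a=(a_1,\ldots,a_{m+1})\in F^{m+1}$ and
\[ \theta_a(u)=\psi\Bigl(\sum_{i\leq m+1}a_iu_{i,m+2}+\sum_{i\geq m+2}u_{i,i+1}\Bigr). \]

\begin{lemma}\label{Column}
The form $D_{Y_m,\theta_a}$ is
\begin{enumerate}
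\item[(i)] zero, if $a=0$;
\item[(ii)] a translate of $\Delta_m$, if $a_1\neq0$;
\item[(iii)] a translate of $\BP_mD$, if $a_1=0$ and $a\neq0$.
\end{enumerate}
\end{lemma}

\textsc{Proof:} The character $\theta_0$ is trivial on $N_{m+1}$, so (i) follows
from Lemma \ref{Cuspidal} and \eqref{stages}. If $a\neq0$, choose
$\gamma\in GL_{m+1}(F)\subset P_n(F)$ with last row $a$. By \eqref{conj},
\[ D_{Y_m,\theta_a}=\bigl(\BP_m(U-V[\gamma e_1])\bigr)\gamma . \]
We can arrange that $\gamma e_1=a_1e_{m+1}$ in case (ii), and that
$\gamma e_1=e_1$ in case (iii). \qed

\begin{proposition}\label{All}
We have $D_Z=0$ if and only if $\CE(n,m)$ holds for $1\leq m\leq n-3$.
\end{proposition}

\textsc{Proof:} Suppose $D_Z=0$. Then $D\alpha_m$ has constant term zero along
the central subgroup $\alpha_m^{-1}Z\alpha_m=\{I+tE_{m+1,n}\}$ of $Y_m$. For
$m\leq n-3$ the character $\psi$ is trivial on this subgroup, so $\Delta_m=0$.

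Conversely, by Lemma \ref{Column} and Fourier inversion,
\begin{equation}\label{induction}
\BP_mD=0\ \text{ and }\ \Delta_m=0\quad\Longrightarrow\quad\BP_{m+1}D=0 .
\end{equation}
Starting from $\Delta_0=\BP_0D=0$, we reach $\BP_{n-2}D=0$. Now take $m=n-2$ in
the lemma. The expansion of $D_Z$ along the last column involves only the
coefficients with $a_1=0$, and these vanish by (i) and (iii). \qed

\medskip

Corollary \ref{Converse} follows at once. Its first assertion comes from Theorem
\ref{CPS} and the proposition. For the second, apply \eqref{induction} once more
to get $D=\BP_{n-1}D=0$.

\begin{remark}\label{Gap}
This comparison with \cite{JL} is not needed in the sequel. Sections 3 and 4 of
that paper deduce $D_Z=0$ from its formula (2.3), which says that the
coefficients of $D$ along
\[ T=\{I+rE_{1,n-1}+sE_{n-1,n}+tE_{1,n}\} \]
vanish for the characters $\psi(\alpha r+\beta s)$ with
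$\alpha,\beta\in F^\times$.

That deduction can be made as follows. Expand $D_Z$ along $N_1N_{n-1}/Z$, whose
characters are $\psi(\sum_{1<i<n}(A_iu_{1,i}+B_iu_{i,n}))$. If $A=0$ or $B=0$,
the coefficient vanishes by Lemma \ref{Cuspidal}. Otherwise, use the middle block
$GL_{n-2}(F)$, which fixes $D$ and sends $(A,B)$ to $(\gamma A,B\gamma^{-1})$. As
$F$ is infinite, a generic $\gamma$ makes $A_{n-1}B_{n-1}\neq0$. The inner
integral over $[T]$ then vanishes, and so $D_Z=0$.

The gap lies in the passage from $\CE(n,n-3)$ to formula (2.3). It uses the step
from $k=2$ to $k=3$ in the proof of \cite[Proposition 2.3]{JL}, where
$I+\beta E_{m+2,1}$ is taken to normalize a subgroup of $U_n$ containing
$I+E_{m+1,m+2}$. But the conjugate of the latter matrix is
$I+E_{m+1,m+2}-\beta E_{m+1,1}$, which is not in $U_n$ for $\beta\neq0$. For this
reason we work from the definition of $\CE(n,n-3)$.
\end{remark}

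\section{Proof of Theorem \ref{Main}}

Assume $\Delta_{n-3}=0$, and fix $m$ with $1\leq m\leq n-4$ and
$\xi_0\in V_\pi$. By Proposition \ref{All}, all we have to show is that
$\Delta_m(\xi_0)=0$. The hypothesis will give us information on
$V[e_{m+1}+\varepsilon e_{n-2}]$ for $\varepsilon\neq0$, and we need it for
$\varepsilon=0$. We shall see that suitable test vectors do not detect a small
$\varepsilon$. They are a variant of the Howe vectors (see \cite{Rod75},
\cite{Bar95}); special vectors at an auxiliary place are also used in
\cite{CPS99}.

\subsection*{The test vectors}
Choose a finite place $v$ such that $G(\CO_v)$ fixes $\xi_0$ and $\psi_v$ has
conductor $\CO_v$. Let $\varpi\in F$ be a uniformizer at $v$, and put
$\Fp=\varpi\CO_v$ and $\Fo=F\cap\CO_v$. Congruences are modulo $\varpi$.

The matrix $d=\mathrm{diag}(I_{m+1},\varpi^2,\varpi^4,\ldots)$ fixes $U$ and
every $V[e_i]$. By \eqref{conj}, for $k\geq m$ the form $\Delta_kd$ is
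$\Delta_k$ computed with $\psi(\varpi^{-2}\,\cdot\,)$ in place of $\psi$. Keeping
$U$ and $V$, we may thus replace $\psi$ by this character and $\xi_0$ by
$d^{-1}\xi_0$. (Lemma \ref{Column}(ii) remains valid, since it uses only the
invariance of $U$ and $V$.) Now $\psi_v$ is trivial on $\Fp^2$ but not on $\Fp$,
and $\xi_0$ is fixed by $Q(\CO_v)$, where $Q$ is the lower parabolic subgroup of
type $(m+1,1,\ldots,1)$.

Put $f=\sum_{i=m+1}^{n-1}E_{i+1,i}$. Then
$\chi(g)=\psi_v(\mathrm{tr}\,f(g-I))$ is a character of $J=I+M_n(\Fp)$. Let
\[ H=\{\xi\in V_\pi:\ g\xi=\chi(g)\xi\text{ for all }g\in J\}, \]
and write $\ell\sim\ell'$ if the two forms agree on $H$. We have
$J=(J\cap Y_m)(J\cap Q)$, with $\chi=\psi$ on the first factor and $\chi=1$ on
the second. So the projection of $\xi_0$ onto $H$ is the average of
$\overline\psi(u)u\xi_0$ over $u\in J\cap Y_m$, and $\Delta_m$ takes the same
value on it as on $\xi_0$. Hence \emph{it suffices to prove $\Delta_m\sim0$}.
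We shall use two observations.
\begin{enumerate}
\item[(a)] If $\ell g=c\,\ell$ for some $g\in J$ and some scalar $c\neq\chi(g)$,
then $\ell\sim0$.
\item[(b)] If $\ell\sim0$, then $\ell g\sim0$ for every $g\in G(\BA)$ with
$g_v\in J$, since $g$ preserves $H$. Consequently $\ell_{N,\theta}\sim0$ whenever
it is defined: as $N(F)$ is dense in $N(F_v)$, every point of $[N]$ is
represented by such a $g$.
\end{enumerate}

\begin{lemma}\label{Edge}
Let $\lambda$ be a row and $z$ a column over $\Fo$ with $\lambda z=0$,
$\lambda fz\equiv0$ and $\lambda f^2z\not\equiv0$. Then the constant term of
$U[\lambda]-V[z]$ along $\{I+tz\lambda\}$ vanishes on $H$.
\end{lemma}

\textsc{Proof:} Expand $\ell=U[\lambda]-V[z]$ along the abelian group of the
matrices $I+p\lambda$, where $p$ is a column with $\lambda p=0$. The characters
trivial on $\{I+tz\lambda\}$ are the $\psi(\mu p)$, where $\mu$ is a rational
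row, taken modulo $F\lambda$, with $\mu z=0$. We must show that each of the
corresponding coefficients $\ell_\mu$ vanishes on $H$.

This follows from (a) unless $\psi_v(\mu p)=\psi_v(\lambda fp)$ for all $p$ with
entries in $\Fp$ and $\lambda p=0$. In that case $\mu-\lambda f$ maps
$\CO_v^n\cap\ker\lambda$ into $\Fp$, so after adding a multiple of $\lambda$ we
have $\mu\equiv\lambda f$. Then $\mu fz\not\equiv0$. Since $\lambda\not\equiv0$
and $\lambda fz\equiv0$, the rows $\mu$ and $\lambda$ are independent.

Choose $\gamma\in G(F)$ with last two rows $\mu,\lambda$ and with
$\gamma z=e_1$. By \eqref{conj}, $\ell_\mu=(\BP_{n-2}D)\gamma$. As
$\Delta_{n-3}=0$, Lemma \ref{Column}(ii) shows that $\BP_{n-2}D$ is fixed by
$I+tE_{1,n-1}$ for all $t\in\BA$. So $\ell_\mu$ is fixed by $I+tz\mu$. But
$\chi(I+tz\mu)=\psi_v(t\mu fz)\neq1$ for some $t\in\Fp$, and (a) applies again.
\qed

\begin{lemma}\label{Pair}
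Let $x=e_{m+1}$ and $y=e_m+e_{m+2}+e_{m+3}$. Then $V[x]\sim V[y]$.
\end{lemma}

\textsc{Proof:} The columns $x$, $y$, $fx=e_{m+2}$ and $fy=e_{m+3}+e_{m+4}$ are
independent modulo $\varpi$. The row $\lambda_0={}^t(e_{m+3}-e_m-e_{m+4})$
annihilates all four, while $\lambda_0f^2x=1$ and $\lambda_0f^2y=-1$.

Let $N$ be the abelian group of the matrices $I+x\mu+y\nu$, where the rows $\mu$
and $\nu$ annihilate $x$ and $y$. The group $N(F)$ fixes $V[x]$ and $V[y]$. The
characters of $[N]$ are
\[ \theta(I+x\mu+y\nu)=\psi(\mu x'+\nu y'), \]
with $x',y'\in F^n$ taken modulo $Fx+Fy$. It is enough to show that
$V[x]_{N,\theta}\sim V[y]_{N,\theta}$ for each $\theta$. As in the previous
proof, both sides vanish on $H$ by (a), unless we can take $x'\equiv fx$ and
$y'\equiv fy$.

In that case $x,y,x',y'$ are part of a basis of $\Fo^n$, so some row
$\lambda\equiv\lambda_0$ over $\Fo$ annihilates all four. Then $N(F)$ fixes
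$U[\lambda]$, and $\theta$ is trivial on the subgroups $\{I+tx\lambda\}$ and
$\{I+ty\lambda\}$ of $N$. Lemma \ref{Edge} applies to $z=x$ and to $z=y$. With
\eqref{stages} and (b), it gives
\[ V[x]_{N,\theta}\sim U[\lambda]_{N,\theta}\sim V[y]_{N,\theta}, \]
as required. \qed

\medskip

\textsc{End of the proof of Theorem \ref{Main}:} The rational matrix
$\gamma=I+\varpi E_{n-2,m+1}$ has its $v$-component in $J$. It fixes $y$ and
sends $x$ to $x+\varpi e_{n-2}$. By Lemma \ref{Pair} and (b),
\[ V[x+\varpi e_{n-2}]=V[x]\gamma^{-1}\sim V[y]\gamma^{-1}=V[y]\sim V[x]. \]
On the other hand, $\delta=I+\varpi^{-1}E_{m+1,n-2}$ lies in $U_n(F)$. So it
fixes $U$ and preserves $Y_{n-3}$ and its character $\psi$. Since
$\delta e_{n-2}$ is proportional to $x+\varpi e_{n-2}$, \eqref{conj} and (b) give
\[ 0=\Delta_{n-3}\,\delta^{-1}=\BP_{n-3}\bigl(U-V[x+\varpi e_{n-2}]\bigr)
\sim\BP_{n-3}\bigl(U-V[x]\bigr). \]
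Apply $\BP_m$ to the last form. By \eqref{stages} and (b), we obtain
$\Delta_m\sim0$. \qed

\begin{remark}\label{Fewer}
For $n\geq5$ the proof of Lemma \ref{Pair} has a global counterpart, with no
congruences. Suppose $D_Z=0$. By \eqref{conj}, $U[\lambda]-V[z]$ has constant
term zero along $\{I+tz\lambda\}$ whenever $\lambda z=0$. Let $x,y\in F^n$ be any
independent columns, and let $N,\theta,x',y'$ be as in that proof. Since
$n\geq5$, some rational row $\lambda\neq0$ annihilates $x,y,x',y'$. Therefore
\[ V[x]_{N,\theta}=U[\lambda]_{N,\theta}=V[y]_{N,\theta}. \]
As $\theta$ is arbitrary, $V[x]=V[y]$. Hence $\Delta_m=\BP_mD$ for all $m$, and
\eqref{induction} gives $U=V$. Thus, for $n\geq5$, the conditions $\CA(n,j)$ with
$1\leq j\leq n-3$ already imply that $\pi$ is cuspidal automorphic. For $n=5$ and
$n=6$ this is the range $j\leq[n/2]$ conjectured in \cite[Section 8]{CPS99}.
\end{remark}

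\begin{thebibliography}{JPSS79}

\bibitem[Bar95]{Bar95}
E. M. Baruch,
{\it Local factors attached to representations of $p$-adic groups and strong
multiplicity one}, Thesis, Yale University, 1995.

\bibitem[Cog02]{Cog02}
J. Cogdell,
{\it $L$-functions and converse theorems for $GL_n$},
Automorphic forms and applications, IAS/Park City Math. Ser. \textbf{12},
Amer. Math. Soc., Providence, RI, 2007, 97--177.

\bibitem[CPS94]{CPS94}
J. Cogdell and I. Piatetski-Shapiro,
{\it Converse theorems for $GL_n$},
Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{79} (1994), 157--214.

\bibitem[CPS99]{CPS99}
J. Cogdell and I. Piatetski-Shapiro,
{\it Converse theorems for $GL_n$, II},
J. Reine Angew. Math. \textbf{507} (1999), 165--188.

\bibitem[JL]{JL}
H. Jacquet and B. Liu,
{\it A remark on a converse theorem of Cogdell and Piatetski-Shapiro},
J. Reine Angew. Math.; arXiv:1604.02033. Our numbering and comments refer to the
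arXiv version.

\bibitem[JPSS79]{JPSS79}
H. Jacquet, I. Piatetski-Shapiro and J. Shalika,
{\it Automorphic forms on $GL(3)$},
Ann. of Math. (2) \textbf{109} (1979), 169--258.

\bibitem[Rod75]{Rod75}
F. Rodier,
{\it Mod\`ele de Whittaker et caract\`eres de repr\'esentations},
Non-commutative harmonic analysis, Lecture Notes in Math. \textbf{466},
Springer, Berlin, 1975, 151--171.

\bibitem[Sha74]{Sha74}
J. Shalika,
{\it The multiplicity one theorem for $GL_n$},
Ann. of Math. (2) \textbf{100} (1974), 171--193.

\end{thebibliography}
\end{document}
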